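\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\no{\noindent}
\def\lsR{\lesssim_R}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Global stability of 2D Taylor--Couette flow]
{Global asymptotic stability of 2D Taylor--Couette flow in the exterior disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 2D Taylor--Couette flow $(Ar+B/r)\mathbf e_\theta$ outside a disk, with the impermeable Navier-slip boundary condition, attracts every perturbation of finite energy, at every Reynolds number. No smallness, regularity or localization is assumed. The energy of the perturbation and its total dissipation are bounded in terms of the initial energy and the Reynolds number, and the energy tends to zero. The same holds for the potential flow circulating around a smooth obstacle of any shape. For localized perturbations of any size outside the disk we find the decay rates. The vorticity approaches a Gaussian whose mass is of order $1/\log t$. Its nonzero modes decay in $L^1$ like $t^{-\kappa}$ for every $\kappa<\frac12\Re\sqrt{1+iB/\nu}$, and this exponent is optimal. The constants are not uniform in the viscosity $\nu$.
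\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A viscous incompressible fluid filling $\Omega=\{x\in\R^2:\ |x|>1\}$ obeys the Navier--Stokes equations
\begin{equation}\label{NS}
\pa_tV-\nu\Delta V+V\cdot\nabla V+\nabla P=0,\qquad \dive V=0 .
\end{equation}
For all real $A$ and $B$, the Taylor--Couette (TC) flow
\begin{equation}\label{TC}
V^\star=\Big(Ar+\frac Br\Big)\mathbf e_\theta=Ax^\perp+BH,\qquad H(x)=\frac{x^\perp}{|x|^2},
\end{equation}
is a steady solution, with Reynolds number $|B|/\nu$. The field $H$ is invariant under the scaling of \eqref{NS}. Its action on a perturbation therefore does not weaken at large distances or large times, and it is not small unless $|B|/\nu$ is. The following results are known.

\begin{itemize}
\item For small $|B|/\nu$ and the no-slip condition, Maekawa \cite{Ma} proved that small $L^2$ perturbations decay. Guillod \cite{Gu} allowed arbitrary $L^2$ perturbations of exterior steady flows that satisfy a smallness condition of Hardy type.
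\item For large $|B|/\nu$, An, He and Li proved stability under small perturbations in the plane \cite{AHL1} and in a bounded annulus \cite{AHL2}.
\item For large $|B|/\nu$ in the exterior disk, Li, Zhang and Zhang \cite{LZZ} considered the Navier-slip condition \eqref{BC} below. They proved asymptotic stability for perturbations of size $c|\nu B|^{1/2}$ in a weighted norm of the vorticity and its radial derivative. Their nonzero modes decay like $1/\log t$ in a weighted $L^2$ norm. This is the work closest to ours.
\end{itemize}

Each of these results requires either the flow or the perturbation to be small. For the decaying Oseen vortex, Gallay and Wayne \cite{GW} proved global stability in the plane in the class of integrable vorticities. Exterior no-slip flows with small circulation were treated in \cite{IKL,GM}. The long-time behavior in the presence of Couette flow on the half plane, with the Navier-slip condition, is studied in \cite{LMZ}.

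We determine the fate of the perturbations above the threshold of \cite{LZZ}. The flow returns to $V^\star$, whatever the Reynolds number and the initial energy.

\subsection{Derivation of the perturbation equation}
Put $U=V-V^\star$ and $W=\curl U$. As in \cite{LZZ}, the boundary condition is
\begin{equation}\label{BC}
U\cdot\mathbf n=0,\qquad W=0\qquad\text{on }\pa\Omega .
\end{equation}
Let $O_\beta$ be the rotation by the angle $\beta$. The substitution $U(t,x)=\nu O_{At}U'(\nu t,O_{-At}x)$ replaces $(\nu,A,B)$ by $(1,0,B/\nu)$, because the Coriolis force is a gradient in two dimensions. With $\nu=1$ and $A=0$, the perturbation solves
\begin{equation}\label{pert}
\pa_tU+W(BH+U)^\perp+\nabla p=\nabla^\perp W,\qquad \dive U=0,\qquad U(0)=U_0 .
\end{equation}
Let $\cH$ be the space of divergence-free $L^2$ fields tangent to the boundary, and let $\cV=\cH\cap H^1$.

Other obstacles lead to nearly the same equation. Let $\mathcal D$ be the exterior of a smooth Jordan curve, and let $\mathcal F:\Omega\to\mathcal D$ be conformal with $\mathcal F(\infty)=\infty$. Then $BH_{\mathcal D}$, with $H_{\mathcal D}=\nabla^\perp\log|\mathcal F^{-1}|$, is a steady flow in $\mathcal D$. After a dilation of $\mathcal D$, the Jacobian $J=|\mathcal F'|^2$ satisfies
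\begin{equation}\label{J}
C^{-1}\le J\le C,\qquad |J-1|\le Cr^{-2}.
\end{equation}
Compose the stream function and the vorticity of a perturbation with $\mathcal F$. This preserves the energy, and the weak form of the perturbation equation becomes
\begin{equation}\label{weak}
\left\{\begin{aligned}
&\frac{d}{dt}(U,\phi)+(W,\curl\phi)+(Wu^\perp,\phi)=0\qquad\text{for all }\phi\in\cV,\\
&u=BH+U,\qquad \curl U=JW,\qquad U(0)=U_0 .
\end{aligned}\right.
\end{equation}
The disk is the case $J=1$. For each $U_0\in\cH$ there is a unique solution in $C([0,\infty);\cH)\cap L^2_{\rm loc}([0,\infty);\cV)$; see Appendix \ref{AppA}.

\subsection{Key ideas}
Take $J=1$ for this discussion. The enstrophy is nonincreasing, but the energy satisfies
\[
\frac12\frac d{dt}\|U\|^2+\|W\|^2=B\int_\Omega \frac{WU^r}{r}\,dx .
\]
The right side has no sign and scales like the dissipation. There is also a concrete obstruction to decay. Put
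\begin{equation}\label{ht}
h_t=e^{-\frac{r^2-1}{4t}}H .
\end{equation}
The flow $BH+ah_t$ has one circulation near the disk and another at infinity, and its distance to $BH$ in $L^2$ grows like $|a|\sqrt{\log t}$. At the scale $\sqrt t$ the disk shrinks to a point, and $BH+ah_t$ becomes an exact solution for every $a$. So no scale-invariant argument can exclude these flows. We write
\begin{equation}\label{av}
U(t)=a(t)h_t+v(t),\qquad a(t)=\frac1{2\pi}\int_0^{2\pi}U^\theta(t,1,\theta)\,d\theta\qquad(t\ge1),
\end{equation}
and proceed in four steps.

\begin{itemize}
\item[(1)] We show that $|a(t)|+\|v(t)\|+\sqrt t\,\|W(t)\|$ is bounded. Between two times $s<t$, the squared norm $\|v\|^2$ can gain only about $\log(t/s)$. A large value must therefore persist over many dyadic time scales, and this requires more dissipation than is available. The logarithmic estimate adapts that of Gallay and Maekawa \cite{GM}. The use of the dissipation is in the spirit of Schonbek's Fourier splitting \cite{Sc}.
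\item[(2)] We rescale, as in \cite{Ca}, and remove the shrinking obstacle by a cut-off of the stream function, as in \cite{ILN}. The limit is a planar flow stirred by a point vortex fixed at the origin. Adapting the uniqueness proofs of \cite{GW,GGL}, we show that $v=0$ in the limit.
\item[(3)] We test the equation with $h_t$. This detects the absorption of vorticity by the wall, which the rescaled limit does not see, and gives $a(t)\to0$.
\item[(4)] Decay of the energy needs the stronger bound $a(t)=o((\log t)^{-1/2})$. We obtain it from space-time estimates for the linearized equation that are square summable over the dyadic time scales and hold for every $B$.
\end{itemize}

\subsection{Main theorems}
Norms without a subscript are $L^2$ norms.

\begin{theorem}\label{thm1}
Let $\nu>0$, $A,B\in\R$ and $R>0$. There is a constant $C$, depending only on $B/\nu$ and $R$, with the following property. For every $U_0\in\cH$ with $\|U_0\|\le R\nu$, the solution $V=V^\star+U$ of \eqref{NS}, \eqref{BC} with $U(0)=U_0$ satisfies
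\begin{equation}\label{main1}
\sup_{t\ge0}\|U(t)\|^2+\nu\int_0^\infty\|W(t)\|^2\,dt\le C\|U_0\|^2
\end{equation}
and
\begin{equation}\label{main2}
\lim_{t\to\infty}\Big(\|U(t)\|+\sqrt{\nu t}\,\|W(t)\|\Big)=0 .
\end{equation}
\end{theorem}

Since $R$ is arbitrary, the TC flow is Lyapunov stable and globally attracting in the energy space. Rotational symmetry is not needed for this.

\begin{theorem}\label{thm2}
Let $\mathcal D$ be the exterior of a smooth Jordan curve. Theorem \ref{thm1} holds with $\Omega$ replaced by $\mathcal D$ and $V^\star$ by $BH_{\mathcal D}$, for every $B\in\R$. The constant then depends also on $\mathcal D$.
\end{theorem}

For localized data outside the disk we obtain the decay rates. Let $W_{\neq}$ be $W$ minus its angular mean, and put
\[
G_t(x)=\frac{e^{-r^2/4t}}{4\pi t},\qquad \|f\|_{(t)}=\sqrt{\nu t}\,\big\|e^{r^2/(10\nu t)}f\big\|,\qquad
\kappa_\star=\frac12\Re\sqrt{1+\frac{iB}{\nu}} .
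\]
Note that $\|f\|_{L^1}\le C\|f\|_{(t)}$ and $\kappa_\star\ge\max\big(\frac12,\sqrt{|B|/(8\nu)}\big)$.

\begin{theorem}\label{thm3}
In the setting of Theorem \ref{thm1}, let $U_0\in\cV$, and assume that $e^{cr^2}W_0\in L^2(\Omega)$ for some $c>0$, where $W_0=\curl U_0$. The size of $U_0$ is arbitrary.
\begin{itemize}
\item[(i)] The limit $I_\infty=\lim_{t\to\infty}\int_\Omega W(t)\log r\,dx$ exists, and
\begin{equation}\label{main3}
\lim_{t\to\infty}\big\|(\log t)W(t)-2I_\infty G_{\nu t}\big\|_{(t)}=0,\qquad
\lim_{t\to\infty}\sqrt{\log t}\,\|U(t)\|=\frac{|I_\infty|}{\sqrt\pi}.
\end{equation}
\item[(ii)] For every $\kappa<\kappa_\star$, we have $\|W_{\neq}(t)\|_{(t)}=O(t^{-\kappa})$ as $t\to\infty$.
\item[(iii)] There are data with $W_0\in C_c^\infty(\Omega)$ such that $\limsup_{t\to\infty}t^\kappa\|W_{\neq}(t)\|_{L^1}=\infty$ for every $\kappa>\kappa_\star$.
\end{itemize}
\end{theorem}

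We add three comments.

\no(a) \textbf{Transition threshold.} The data of \cite{LZZ} belong to $\cV$, so Theorem \ref{thm1} applies to them and to all their multiples. Under \eqref{BC}, any transition caused by a finite-energy perturbation is transient. A threshold can only concern the uniformity in $\nu$ of the relaxation.

\no(b) \textbf{The rates.} The proof gives $|I_\infty-\int W_0\log r\,dx|\le C\|U_0\|^2/\nu$, and the left side is zero for radial data. So $I_\infty$ does not vanish in general, and the logarithmic rates in \eqref{main3} cannot be improved. They are the rates of the exterior Dirichlet heat flow, cf.\ \cite{GS}. For the nonzero modes, it is remarked in \cite{LZZ} that the nonlinear method there reaches at most a small power of $t$. For Gaussian-localized data, (ii) and (iii) show that the eventual exponent is of order $\sqrt{|B|/\nu}$ at high Reynolds number.

\no(c) \textbf{What is not proved.} Our constants come from compactness arguments. They are neither explicit nor uniform in $\nu$, so we do not improve the $\nu$-uniform estimates of \cite{LZZ} below their threshold. The no-slip condition is not treated.

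The paper is organized as follows.
\begin{itemize}
\item Section \ref{S2} contains the energy estimates, and Section \ref{S3} carries out step (1).
\item Section \ref{S4} carries out steps (2) and (3).
\item Section \ref{S5} contains the linear estimates for step (4).
\item Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{S6}, and Theorem \ref{thm3} in Section \ref{S7}.
\end{itemize}

\subsection{Notations}
We write $r=|x|$, $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\pa_2,\pa_1)$, and $K=H/(2\pi)$ for the Biot--Savart kernel. The $L^p$ norm on $\Omega$ or $\R^2$ is $\|\cdot\|_p$, and $(\cdot,\cdot)$ is the $L^2$ product. Functions on $\Omega$ are extended by zero when needed. The subscript $\sigma$ denotes divergence-free fields. The subscript $\neq$ means that the angular mean has been removed; for a vector field, it is removed from the polar components.

From now on $\nu=1$, $A=0$, and $U$ solves \eqref{weak} with $\|U_0\|\le R$. Constants implied by $\lesssim$ depend only on $B$ and $J$. Those implied by $\lsR$ may depend also on $R$. We put
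\[
g(t)=\|J^{1/2}W(t)\|,\qquad \cE(T)=\sup_{t\le T}\|U(t)\|+\|g\|_{L^2(0,T)},\qquad \cP(t)=\int_\Omega\frac{|W||U^r|}{r}\,dx,
\]
and, with $a$ and $v$ as in \eqref{av},
\[
\rho(t)=t^{1/4}\|U(t)\|_4\quad(0<t<1),\qquad \rho(t)=|a(t)|+t^{1/4}\|v(t)\|_4\quad(t\ge1).
\]
Note that $U^r=v^r=U^r_{\neq}$.

\section{Fundamental energy estimates}\label{S2}

The estimates of the vorticity do not depend on the size of the velocity.

\begin{lemma}\label{lem-vort}
For $0<s<t$ we have $g(t)^2+2\int_s^t\|\nabla W\|^2=g(s)^2$. Moreover,
\begin{equation}\label{vort}
\sqrt t\,g(t)\le\cE(t),\qquad \|W(t)\|_\infty\lesssim \frac{g(t/2)}{t^{1/2}},\qquad
\Big\|\frac{W(t)}r\Big\|_{4/3}+\Big\|\frac{W(t)}r\Big\|\lesssim \frac{g(t/2)}{t^{1/4}} .
\end{equation}
\end{lemma}
\begin{proof}
In the physical domain, the vorticity solves a transport-diffusion equation with divergence-free drift and zero boundary values, and $g$ is its $L^2$ norm. This gives the identity. Hence $g$ is nonincreasing, which gives the first bound. The second is Nash's $L^2$--$L^\infty$ estimate \cite{Na}; the drift drops out of the $L^p$ identities on which it rests. For the third, use $\|W\|_\infty$ on $\{r<\sqrt t\}$ and $\|W\|$ on $\{r>\sqrt t\}$.
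\end{proof}

\begin{lemma}\label{lem-rel}
Let $k$ be a time-independent linear combination of fields $h_s$. Then
\begin{equation}\label{rel}
\frac12\frac d{dt}\|U+k\|^2+g^2=-(W,\curl k)+\int_\Omega WU^r(BH-k)^\theta\,dx .
\end{equation}
\end{lemma}
\begin{proof}
Test \eqref{weak} with $U+k=u-(BH-k)$, and use $u^\perp\cdot u=0$ and $u^\perp\cdot\mathbf e_\theta=U^r$.
\end{proof}

\begin{lemma}\label{lem-log}
For all $t>0$,
\begin{gather}
\cE(t)\lesssim e^{Ct}\|U_0\|,\qquad \int_0^1\cP\lesssim\|U_0\|^2,\qquad \rho(t)\lesssim\cE(t),\label{crude}\\
\|WU\|_{4/3}\lesssim\rho(t)\,t^{-1/4}g(t/2),\qquad \cP(t)\lesssim t^{-1/4}g(t/2)\|U^r(t)\|_4,\label{prod}
\end{gather}
where $C$ depends only on $B$ and $J$. For $t\ge1$ we have $|a(t)|\lsR1$.
\end{lemma}
\begin{proof}
The first two bounds follow from \eqref{rel} with $k=0$, since $\cP\lesssim g\|U\|$. For $t\ge1$, Lemmas \ref{lem-h} and \ref{lem-circ} give
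\begin{equation}\label{avE}
|a(t)|\,\|h_t\|+\|v(t)\|\lesssim\cE(t),\qquad \|\curl v(t)\|\lesssim g(t)+|a(t)|t^{-1/2}.
\end{equation}
Since $v$ has zero circulation, Lemma \ref{lem-circle} gives $\rho(t)\lesssim\cE(t)$. For $t<1$ this bound follows from \eqref{H1}. H\"older's inequality, \eqref{vort} and $|h_t|\le1/r$ give \eqref{prod}.

Now let $T\ge1$ and $k=Bh_T$. By Lemma \ref{lem-h}, the right side of \eqref{rel} is $\lesssim T^{-1/2}g\,(1+\|U+k\|)$. Gronwall's inequality on $[0,T]$ gives $\cE(T)\lesssim\|U_0\|+\|h_T\|$. Then \eqref{avE} gives $|a(T)|\lsR1$.
\end{proof}

\section{Scale-invariant estimates for large data}\label{S3}

The main result of this section is the following.

\begin{proposition}\label{prop-bound}
For $t\ge1$ we have $|a(t)|+\|v(t)\|+\sqrt t\,\|\curl v(t)\|\lsR1$. For all $t>0$,
\begin{equation}\label{unif}
\rho(t)+\sqrt t\,g(t)+t\|W(t)\|_\infty+t^{3/4}\|Wu\|_{4/3}+t\,\cP(t)\lsR1 .
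\end{equation}
\end{proposition}

Fix $T\ge2$ and put
\[
N(t)=1+\|v(t)\|+\sqrt t\,g(t),\qquad m=\max_{1\le t\le T}N(t).
\]
By Lemmas \ref{lem-vort}, \ref{lem-log} and \ref{lem-circle},
\begin{equation}\label{mbounds}
\sqrt t\,g(t)+t\|W(t)\|_\infty\lsR m\quad(0<t\le T),\qquad t^{1/4}\|v(t)\|_4\lsR m\quad(1\le t\le T).
\end{equation}
We first show that $N$ grows slowly.

\begin{lemma}\label{lem-slow}
There is $C_1=C_1(B,J,R)$ such that, for $1\le s\le t/2$ and $t\le T$,
\begin{equation}\label{slow}
N(t)^2+\int_s^tg^2\le C_1\Big(\|v(s)\|^2+m+\log\frac ts\Big).
\end{equation}
\end{lemma}
\begin{proof}
Put $\gamma=B+a(s)$, so that $|\gamma|\lsR1$. Put
\[
s_*=m^{-4}s,\qquad k=Bh_t-\gamma h_{s_*},\qquad Z(t')=U(t')+k\quad(s\le t'\le t).
\]
Since $Z(s)=v(s)+a(s)(h_s-h_{s_*})+B(h_t-h_{s_*})$, Lemma \ref{lem-h} gives
\[
\|Z(s)\|^2\lsR\|v(s)\|^2+\log(t/s_*)\lesssim\|v(s)\|^2+m+\log(t/s).
\]
We have $BH-k=B(H-h_t)+\gamma h_{s_*}$ and $U^r=Z^r=v^r$. By Lemma \ref{lem-h}, \eqref{vort} and \eqref{mbounds}, the right side of \eqref{rel} at time $t'$ is
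\begin{align*}
&\lsR\|W\|_\infty+t^{-1/2}g\|Z\|+\|W\|_\infty\|v\|_4\,s_*^{1/4}\\
&\lsR t'^{-1/2}g(t'/2)+t^{-1/2}g\|Z\|+m\,s^{1/4}t'^{-5/4}.
\end{align*}
The integral of the last term over $[s,t]$ is at most $4m$. For the first term, if $s\le t_1\le t$,
\[
\int_s^{t_1}\frac{g(t'/2)}{\sqrt{t'}}\,dt'\lsR m+\int_s^{t_1}\frac{g(t')}{\sqrt{t'}}\,dt'\le m+\sqrt{\log(t/s)}\;\|g\|_{L^2(s,t_1)} .
\]
Young's inequality now gives
\[
\|Z(t_1)\|^2+\int_s^{t_1}g^2\lsR\|v(s)\|^2+m+\log\frac ts+\frac1t\int_s^{t_1}\|Z\|^2 .
\]
By Gronwall's inequality, $\|Z(t)\|^2+\int_s^tg^2$ is bounded by the right side of \eqref{slow}. So is $tg(t)^2$, which is at most $2\int_s^tg^2$.

Finally, put $\phi=U(t)-a(s)h_t=Z(t)-\gamma(h_t-h_{s_*})$. In the notation of Lemma \ref{lem-circ}, $v(t)=\phi-a[\phi]h_t$. That lemma gives $\|v(t)\|\lesssim\|\phi\|+\sqrt t\,\|\curl\phi\|$, and therefore
\[
\|v(t)\|\lsR\|Z(t)\|+\sqrt{\log(t/s_*)}+\sqrt t\,g(t)+1 .\qedhere
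\]
\end{proof}

Next we show that $\|v(t)\|$ is much smaller than $m$ when the dissipation shortly before $t$ is moderate. Put
\[
D(t)=1+\sqrt t\,g(t/2),\qquad Q(t)=t^{-1/4}\int_0^tD(s)^2s^{-3/4}\,ds .
\]

\begin{lemma}\label{lem-good}
For $t\ge1$,
\begin{equation}\label{self}
\begin{split}
\|v(t)\|^2\le{}&|(U_0,v(t))|+\|\curl v(t)\|\int_0^t\|W\|\\
&+\|v(t)\|_4\Big(|a(t)|\,\|h_t\|_{4/3}+\int_0^t\|Wu\|_{4/3}\Big).
\end{split}
\end{equation}
Consequently, $\|v(t)\|^2\lsR m\,Q(t)^2$ for $1\le t\le T$.
\end{lemma}
\begin{proof}
Integrating \eqref{weak} over $[0,t]$ with the fixed test field $\phi=v(t)$ gives \eqref{self}.

Since $g$ is nonincreasing, $1\le D(t)^2\lesssim Q(t)$. By \eqref{avE}, $\|\curl v(s)\|\lsR s^{-1/2}D(s)$ for $s\ge1$. Hence Lemma \ref{lem-circle} and \eqref{crude} give $\rho(s)\lsR(mD(s))^{1/2}$ for $0<s\le T$. By \eqref{vort} and \eqref{prod}, $\|Wu(s)\|_{4/3}\lsR m^{1/2}D(s)^{3/2}s^{-3/4}$. Therefore
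\[
\int_0^t\|W\|\lesssim t^{1/2}Q(t),\qquad \int_0^t\|Wu\|_{4/3}\lsR m^{1/2}t^{1/4}Q(t).
\]
Inserting these bounds into \eqref{self}, we get $\|v\|^2\lsR m+DQ+mD^{1/2}Q\lesssim mQ^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-bound}]
By \eqref{mbounds} and the estimates of Section \ref{S2}, it suffices to prove $m\lsR1$ uniformly in $T$. Choose $t\in[1,T]$ with $N(t)=m$. By \eqref{crude} and \eqref{avE}, we may assume that $t\ge2$ and that $m$ is large in terms of $B$, $J$ and $R$.

Put $L=m^2/(2C_1)\ge2$ and $s_0=te^{-L}$. Inequality \eqref{slow} with $s=1$ shows that $\log t\ge L$, so $s_0\ge1$. Using \eqref{slow} with $s=s_0$, and \eqref{mbounds}, we obtain
\[
\int_{s_0}^tD(s)^2\frac{ds}s\lsR L+m^2\lsR L,\qquad Q(s_0)\lsR m^2\lsR L .
\]
By Fubini's theorem,
\[
\int_{s_0}^tQ(s)\frac{ds}s\le4Q(s_0)+4\int_{s_0}^tD(s)^2\frac{ds}s\lsR L .
\]
Hence $Q(s)\lsR1$ for some $s\in[s_0,t/2]$. Lemma \ref{lem-good} gives $\|v(s)\|^2\le C_2m$, with $C_2=C_2(B,J,R)$. For this $s$, \eqref{slow} reads
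\[
m^2\le C_1(C_2+1)m+\tfrac12m^2 .
\]
Thus $m\le2C_1(C_2+1)$.
\end{proof}

The circulation $a(t)$ changes on a slower time scale.

\begin{lemma}\label{lem-a}
For $1\le s\le t$,
\begin{equation}\label{a-est}
|a(t)|\,\|h_t\|^2\lsR|(U_0,h_t)|+1+\int_0^t\cP,\qquad |a(t)-a(s)|\,\|h_t\|^2\lsR\sqrt{t/s}.
\end{equation}
\end{lemma}
\begin{proof}
Test \eqref{weak} with $h_t$. By Lemma \ref{lem-h} and \eqref{unif}, for $0\le s\le t$,
\[
|(U(t)-U(s),h_t)|\lesssim t^{-1/2}\int_s^tg+\int_s^t\cP\lsR1+\int_s^t\cP .
\]
Apply Lemma \ref{lem-circ} to $U(t)$ and to $U(t)-U(s)$, and use \eqref{unif} again.
\end{proof}

\section{Rigidity of the rescaled limits}\label{S4}

\subsection{The planar flow around a fixed point vortex}
In this subsection all functions are defined on $\R^2$. Put $G=G_t$, $h=e^{-r^2/4t}H$ and $\Theta=H-h=2\pi K*G$. We use the following known facts. The Gaussian and H\"older bounds are due to Osada \cite{Os}; see also \cite{GMO}. The sharp $L^p$ bound is due to Carlen and Loss \cite{CL}, and also follows from the symmetrization result in \cite[Section 4]{GGL}.

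\begin{lemma}[\cite{Os,GMO,CL}]\label{lem-Osada}
Let $b=K*\mu$ be smooth on $(0,\infty)\times\R^2$ and bounded together with its derivatives, and let $\|\mu(t)\|_1\le M$ for all $t$. The fundamental solution $\Gamma(t,x;s,y)$ of $\pa_t+b\cdot\nabla-\Delta$ is a probability density in $x$, and
\begin{equation}\label{Gamma}
\Gamma\le\frac C{t-s}\exp\Big(-\frac{|x-y|^2}{C(t-s)}\Big),\qquad \|\Gamma(t,\cdot\,;s,y)\|_p\le\|G_{t-s}\|_p\quad(p\ge1),
\end{equation}
with $C=C(M)$. On $\{t-s\ge\delta\}$ it is H\"older continuous in all its variables, with exponent and constant depending only on $M$ and $\delta$.
\end{lemma}

\begin{proposition}\label{prop-rigid}
Let $a,B\in\R$, let $z:(0,\infty)\to H^1_\sigma(\R^2)$ be measurable, and put
\[
u=BH+ah+z,\qquad \zeta=\curl z,\qquad \omega=\zeta-2\pi aG .
\]
Assume that $\|z(t)\|+\sqrt t\,\|\omega(t)\|+t\|\omega(t)\|_\infty$ is bounded and that $\omega\in L^2_{\rm loc}((0,\infty);H^1)$. Assume also that
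\begin{equation}\label{limit}
(z(t),\phi)+\int_0^t\big[(\zeta,\curl\phi)+(\omega u^\perp,\phi)\big]ds=0\qquad\text{for all }t>0,\ \phi\in H^1_\sigma(\R^2).
\end{equation}
Then $z=0$.
\end{proposition}
\begin{proof}
Constants in this proof may depend on the given solution. Put $\gamma=B+a$, so that $u=z+B\Theta+\gamma h$. The hypotheses give $\|\omega u\|_{4/3}\le Ct^{-3/4}$.

\no{\bf Step 1.} The vorticity is bounded in $L^1$.

The field $G(B\Theta+\gamma h)^\perp$ is a gradient. Hence, up to a gradient, $\omega u^\perp=\dive F+f$, where
\[
F=z\otimes z+B(\Theta\otimes z+z\otimes\Theta),\qquad f=\gamma(\zeta h-2\pi Gz)^\perp .
\]
We have $\|z\otimes z\|_1\le C$, $\|\Theta\otimes z\|_{4/3}\le Ct^{-1/4}$, $\|f\|_1\le Ct^{-1/2}$ and $\|f\|_{4/3}\le Ct^{-3/4}$. Let $\mathbb P$ be the Leray projection. By \eqref{limit},
\[
z(t)=-\int_0^te^{(t-s)\Delta}\mathbb P(\dive F+f)\,ds .
\]
The kernel of $e^{t\Delta}\mathbb P\dive$ has $L^p$ norm $Ct^{1/p-3/2}$ for $p\ge1$. Therefore
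\[
\|z(t)\|_{4/3}\le C\int_0^t\big[(t-s)^{-3/4}+(t-s)^{-1/2}s^{-1/4}+s^{-3/4}\big]ds\le Ct^{1/4},
\]
and so $\|F\|_1\le C$. Taking the curl, we write
\[
\zeta(t)=-\int_0^{t/2}e^{(t-s)\Delta}\curl(\dive F+f)\,ds-\int_{t/2}^te^{(t-s)\Delta}\dive(\omega u)\,ds .
\]
The first integral has $L^p$ norm at most $Ct^{1/p-1}$ for all $p\ge1$. The second has $L^{4/3}$ norm at most $Ct^{-1/4}$. Hence $\|\omega\|_{4/3}\le Ct^{-1/4}$, and
\[
\|\omega u\|_1\le\|\omega\|\|z\|+|B|\|\omega\|_{4/3}\|\Theta\|_4+|\gamma|\|\omega\|_\infty\|h\|_1\le Ct^{-1/2}.
\]
The same formula now gives $\|\omega(t)\|_1\le C$. Put $\alpha=-2\pi a$. Since $\|z(t)\|_{4/3}\to0$ as $t\to0$, we have
\[
\pa_t\omega+\dive(\omega u)=\Delta\omega,\qquad u=\gamma H+K*\omega,\qquad \omega(t)\overset{*}{\rightharpoonup}\alpha\delta_0\quad(t\to0).
\]

\no{\bf Step 2.} The vorticity has one sign.

Let $H_\eps$ be the convolution of $H$ with a nonnegative radial mollifier supported in $\{r<\eps\}$. It is azimuthal, $|H_\eps|\le1/r$, and $H_\eps=H$ for $r\ge\eps$. Let $\mu_\eps$ be a mollification of $\omega$ in space and forward in time. Lemma \ref{lem-Osada} applies to $u_\eps=\gamma H_\eps+K*\mu_\eps$, with $M$ independent of $\eps$. Let $\Gamma_\eps$ be the fundamental solution.

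Fix $s>0$, and put $\omega_\eps(t)=\int\Gamma_\eps(t,\cdot\,;s,y)\omega(s,y)\,dy$. An azimuthal field does not transport radial functions, so
\[
(\pa_t+u_\eps\cdot\nabla-\Delta)(\omega_\eps-\omega)=\dive\big(\gamma(H-H_\eps)\omega_{\neq}+\omega\,K*(\omega-\mu_\eps)\big).
\]
Since $\|\omega_{\neq}/r\|\le\|\nabla\omega\|$, the field under the divergence tends to zero in $L^2((s,t)\times\R^2)$. The energy estimate gives $\omega_\eps(t)\to\omega(t)$ in $L^2$.

Along a subsequence, $\Gamma_\eps$ converges locally uniformly to a kernel $\Gamma$ with the properties listed in Lemma \ref{lem-Osada}. Thus $\omega(t,x)=\int\Gamma(t,x;s,y)\omega(s,y)\,dy$. As $s\to0$, the functions $\Gamma(t,x;s,\cdot)$ converge uniformly to a continuous function vanishing at infinity. By Step 1,
\[
\omega(t,x)=\alpha\,\varrho(t,x),\qquad \varrho(t,x)=\Gamma(t,x;0,0).
\]
If $\alpha=0$, then $\zeta=0$ and $z=0$. Assume $\alpha\ne0$.

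\no{\bf Step 3.} The vorticity is Gaussian.

We have $x\cdot H=0$, and $\int x\cdot(K*\omega)\,\omega\,dx=0$ because $K$ is odd and $x\cdot K(x)=0$. So the equation and the Gaussian bound give $\int r^2\varrho\,dx=4t$. Hence $\int\varrho\log G=\int G\log G$.

By \eqref{Gamma}, $\int\varrho^p\le\int G^p$ for $p\ge1$, with equality at $p=1$. Differentiating at $p=1$ gives $\int\varrho\log\varrho\le\int G\log G$. Thus $\int\varrho\log(\varrho/G)\le0$, and Jensen's inequality forces $\varrho=G$. Therefore $\zeta=0$ and $z=0$.
\end{proof}

\subsection{Smallness at most time scales}
We measure the initial data at the scale $\sqrt t$ by
\[
d(t)=\sqrt t\,\|\nabla e^{t\Delta}U_0\|_{L^2(\R^2)},
\]
where $e^{t\Delta}$ is the heat semigroup of the plane. By Plancherel's theorem,
\begin{equation}\label{d}
\int_0^\infty d(t)^2\frac{dt}t\le\frac{R^2}2,\qquad \lim_{t\to\infty}d(t)=0 .
\end{equation}

\begin{lemma}\label{lem-blow}
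For each $\eps>0$ there is $\delta=\delta(\eps,B,J,R)\in(0,1)$ such that $t^{1/4}\|v(t)\|_4\le\eps$ whenever $t\ge1/\delta$ and $d(t)\le\delta$.
\end{lemma}
\begin{proof}
Suppose not. Then there are solutions $U^n$ with $\|U_0^n\|\le R$, and times $t_n=\lambda_n^2\to\infty$, such that $d^n(t_n)\to0$ and $t_n^{1/4}\|v^n(t_n)\|_4>\eps$. Let $\tilde v^n$ be the field on $\R^2$ associated with $v^n$ by Lemma \ref{lem-circle}. By Proposition \ref{prop-bound}, for $t\ge1$,
\begin{equation}\label{vtilde}
\|\tilde v^n(t)\|+\sqrt t\,\|\nabla\tilde v^n(t)\|\lsR1,\qquad \|v^n(t)-\tilde v^n(t)\|_{L^2(\Omega)}\lesssim\|\tilde v^n(t)\|_4\lsR t^{-1/4}.
\end{equation}
For points $x_n$ to be chosen, put
\[
z_n(t,x)=\lambda_n\tilde v^n\big(\lambda_n^2t,\lambda_n(x+x_n)\big),\qquad \omega_n(t,x)=\lambda_n^2W^n\big(\lambda_n^2t,\lambda_n(x+x_n)\big).
\]
Define $U_n$ and $u_n$ from $U^n$ and $u^n$ in the same way as $z_n$.

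The fields $z_n(1)$ are bounded in $H^1$, and $\|z_n(1)\|_4\ge\eps/2$. Summing Ladyzhenskaya's inequality over unit squares gives $\|z\|_4^4\le C\|z\|_{H^1}^2\sup_y\|z\|^2_{L^2(|x-y|<1)}$. Passing to a subsequence, we can therefore choose $x_n$ so that $z_n(1)$ has a nonzero weak limit, and either $x_n=0$ for all $n$ or $|x_n|\to\infty$.

Suppose first that $x_n=0$. The data $U_n(0)$ are bounded in $L^2$, and $\|\nabla e^\Delta U_n(0)\|=d^n(t_n)\to0$. Hence $U_n(0)\rightharpoonup0$. For $\phi\in C^\infty_{c,\sigma}(\R^2\setminus\{0\})$ and large $n$, \eqref{weak} gives
\begin{equation}\label{weak-n}
(U_n(t),\phi)-(U_n(0),\phi)+\int_0^t\big[(\omega_n,\curl\phi)+(\omega_nu_n^\perp,\phi)\big]ds=0 .
\end{equation}
By \eqref{unif}, the integrand is $O(s^{-1/2}+s^{-3/4})$ uniformly in $n$. So the functions $(U_n(\cdot),\phi)$ are equicontinuous. By Lemma \ref{lem-a}, along a subsequence, $a^n(\lambda_n^2t)$ converges to a number $a$ independent of $t>0$. By \eqref{vtilde}, Lemma \ref{lem-dense} and a diagonal argument, we may assume that $z_n(t)\rightharpoonup z(t)$ in $H^1(\R^2)$ for every $t>0$. In particular $z(1)\ne0$.

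Define $u$, $\zeta$ and $\omega$ as in Proposition \ref{prop-rigid}. We have $\curl v^n=JW^n-a^n\curl h_t$ and $\|(J-1)W^n(t)\|\lsR1/t$. Hence $\omega_n(t)\rightharpoonup\omega(t)$ in $L^2$ for every $t>0$. By Rellich's theorem, $u_n(t)\to u(t)$ in $L^2_{\rm loc}(\R^2\setminus\{0\})$. Dominated convergence in \eqref{weak-n} gives
\[
(ah(t)+z(t),\phi)+\int_0^t\big[(\omega,\curl\phi)+(\omega u^\perp,\phi)\big]ds=0 .
\]
Away from the origin, $h$ solves the heat equation with zero initial data, and $\curl h=-2\pi G$. This yields \eqref{limit} for our test fields, and then for all $\phi\in H^1_\sigma(\R^2)$ by Lemma \ref{lem-dense}. The other hypotheses of Proposition \ref{prop-rigid} follow from \eqref{vtilde}, \eqref{unif} and the identity in Lemma \ref{lem-vort}. So $z=0$, a contradiction.

If $|x_n|\to\infty$, the obstacle leaves every compact set, and the rescaled fields $H$ and $h_t$ tend to zero locally. The same argument gives \eqref{limit} with $a=B=0$, and again $z=0$.
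\end{proof}

\begin{proposition}\label{prop-small}
We have $\rho(t)\to0$ as $t\to\infty$. Moreover, for each $\eps>0$,
\begin{equation}\label{bad}
\int_{\{t\ge1:\ \rho(t)>\eps\}}\frac{dt}t\le C(\eps,B,J,R).
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{lem-blow} and \eqref{d}, both statements hold with $t^{1/4}\|v(t)\|_4$ in place of $\rho(t)$. By \eqref{prod} and \eqref{unif}, $t\,\cP(t)\lsR t^{1/4}\|v(t)\|_4\lsR1$ for $t\ge1$. Hence, for every $\eps'>0$,
\[
\int_0^t\cP\lsR\eps'\log t+C(\eps',B,J,R).
\]
Since $\|h_t\|^2$ is comparable to $\log(2+t)$, Lemma \ref{lem-a} gives
\[
|a(t)|\lsR\eps'+\frac{C(\eps',B,J,R)}{\sqrt{\log(2+t)}} .
\]
Thus $a(t)\to0$ uniformly over $\|U_0\|\le R$, and the proposition follows.
\end{proof}

\section{Space-time estimates in nonzero modes}\label{S5}

For $T\ge1$ put
\[
Y(T)=\Big(\int_1^Tt^{-1/2}\|U_{\neq}(t)\|_4^2\,dt\Big)^{1/2}.
\]
The goal of this section is the following estimate. Its constant does not depend on $R$.

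\begin{proposition}\label{prop-Y}
For $T\ge1$,
\begin{equation}\label{Y}
Y(T)\lesssim\|U_0\|+\|\rho\,g(\cdot/2)\|_{L^2(0,T)}+\|W/r\|_{L^2(0,T;L^2)} .
\end{equation}
\end{proposition}

\subsection{The linearized vorticity operator}
On $L^2_{\neq}(\Omega)$, let $\cT=-\Delta+Br^{-2}\pa_\theta$, with domain $H^2\cap H^1_0$, and let $\mathfrak a$ be its form. Since $\|\varphi/r\|\le\|\nabla\varphi\|$ on nonzero modes,
\[
\Re\,\mathfrak a(\varphi,\varphi)=\|\nabla\varphi\|^2,\qquad |\mathfrak a(\varphi,\psi)|\le(1+|B|)\|\nabla\varphi\|\|\nabla\psi\| .
\]
So $\cT$ is sectorial with vertex $0$ and generates a bounded analytic semigroup \cite[Chapters VI and IX]{Ka}. In particular,
\begin{equation}\label{analytic}
\|e^{-t\cT}\varphi\|+\sqrt t\,\|\nabla e^{-t\cT}\varphi\|+t\|\cT e^{-t\cT}\varphi\|\lesssim\|\varphi\| .
\end{equation}
The adjoint $\cT^*$ is obtained by changing the sign of $B$, so it satisfies the same estimates as $\cT$.

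\begin{lemma}\label{lem-T}
For $\varphi\in H^1_0\cap L^2_{\neq}$, the function $\varphi(t)=e^{-t\cT}\varphi$ satisfies
\[
\|\nabla\varphi(t)\|\lesssim\|\nabla\varphi\|,\qquad \|\Delta\varphi(t)\|\lesssim\min\big(t^{-1}\|\varphi\|,\ t^{-1/2}\|\nabla\varphi\|\big).
\]
\end{lemma}
\begin{proof}
We first show that $\|\Delta f\|\lesssim\|\cT f\|$. We may assume that $B\ne0$ and $f=r\psi(r)e^{ik\theta}$ with $k\neq0$. Integration by parts gives
\[
(\cT f,r^{-2}f)=\|\psi'\|^2+(k^2-1)\|\psi/r\|^2+i\big(kB\|\psi/r\|^2+2\Im(\psi/r,\psi')\big).
\]
Put $\ell=\|\psi/r\|=\|r^{-2}f\|$ and $n=\|\cT f\|$. If $|k|\ge2$, the real part gives $|k|\ell\le n$. If $|k|=1$, it gives $\|\psi'\|^2\le n\ell$. The imaginary part then gives $|B|\ell\le n+2\sqrt{n\ell}$, so $|B|\ell\le(2+4/|B|)n$. In both cases $\|Br^{-2}\pa_\theta f\|\lesssim n$, which proves the claim.

By \eqref{analytic} and the identity $(\cT\varphi(t),\psi)=\mathfrak a(\varphi,e^{-t\cT^*}\psi)$, we have $\|\cT\varphi(t)\|\lesssim t^{-1/2}\|\nabla\varphi\|$. Together with \eqref{analytic}, this gives the bound on $\Delta\varphi(t)$. It also gives $\|\varphi(t)-\varphi\|\lesssim t^{1/2}\|\nabla\varphi\|$. Hence
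\[
\|\nabla\varphi(t)\|^2=\Re\,\mathfrak a(\varphi(t),\varphi)+\Re(\cT\varphi(t),\varphi(t)-\varphi)\lesssim\|\nabla\varphi(t)\|\|\nabla\varphi\|+\|\nabla\varphi\|^2 .\qedhere
\]
\end{proof}

\subsection{The linearized velocity semigroup}
Put $\mathfrak b(\omega,\phi)=(\omega,\curl\phi)+B(\omega H^\perp,\phi)$. The linear problem
\[
\frac d{dt}(f,\phi)+\mathfrak b(\curl f,\phi)=0\qquad(\phi\in\cV_{\neq})
\]
defines a strongly continuous semigroup $S(t)$ on $\cH_{\neq}$. Taking $\phi=\nabla^\perp\varphi$ shows that $\curl S(t)f=e^{-t\cT}\curl f$ for $f\in\cV_{\neq}$. For such $f$ we also have $\|f\|=\|\curl f\|_{-1}$, where
\[
\|\omega\|_{-1}=\sup\big\{|(\omega,\varphi)|:\ \varphi\in H^1_0\cap L^2_{\neq},\ \|\nabla\varphi\|\le1\big\}.
\]
Let $\mathbb P_{\neq}$ be the orthogonal projection onto $\cH_{\neq}$.

\begin{lemma}\label{lem-S}
For $f\in\cH_{\neq}$ and $F\in L^{4/3}\cap L^2$,
\[
\int_0^\infty t^{-1/2}\|S(t)f\|_4^2\,dt\lesssim\|f\|^2,\qquad \|S(t)\mathbb P_{\neq}F\|_4\lesssim t^{-1/2}\|F\|_{4/3}.
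\]
\end{lemma}
\begin{proof}
Decompose $f=\sum_{j\in\Z}f_j$ orthogonally, where $f_j=\nabla^\perp\Phi_j$ and $\Phi_j$ lies in the spectral subspace $[4^j,4^{j+1})$ of the Dirichlet operator $-\Delta$. Then $\|\Delta\Phi_j\|\le2^{j+1}\|f_j\|$ and $\|\Phi_j\|\le2^{-j}\|f_j\|$. We have
\[
(\curl S(t)f_j,\varphi)=(\Delta\Phi_j,e^{-t\cT^*}\varphi).
\]
Integrating by parts zero, one or two times, and using Lemma \ref{lem-T}, we get
\[
\|S(t)f_j\|\lesssim\min\big(1,\,2^{-j}t^{-1/2}\big)\|f_j\|,\qquad \|\curl S(t)f_j\|\lesssim\min\big(2^j,\,2^{-j}t^{-1}\big)\|f_j\| .
\]
Fields in $\cV_{\neq}$ have zero circulation. So Lemma \ref{lem-circle} gives
\begin{equation}\label{dyadic}
t^{1/4}\|S(t)f\|_4\lesssim\sum_j\vartheta(2^j\sqrt t)\|f_j\|,\qquad \vartheta(y)=\min(y^{1/2},y^{-1}).
\end{equation}
Both $\sum_j\vartheta(2^j\sqrt t)$ and $\int_0^\infty\vartheta(2^j\sqrt t)\,dt/t$ are bounded. The first estimate follows by the Cauchy--Schwarz inequality.

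If $f=\mathbb P_{\neq}F$, then $\|f_j\|^2=(F,f_j)\lesssim2^{j/2}\|F\|_{4/3}\|f_j\|$ by Lemma \ref{lem-circle}. The second estimate follows from \eqref{dyadic}, since $\sum_j2^{j/2}\vartheta(2^j\sqrt t)\lesssim t^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-Y}]
Put $q=((J-1)W)_{\neq}$ for $t\le T$, and $q=0$ for $t>T$. For $\phi\in\cV_{\neq}$ and $t\le T$, equation \eqref{weak} reads
\[
\frac d{dt}(U_{\neq},\phi)+\mathfrak b(\curl U_{\neq},\phi)=-(WU^\perp,\phi)+\mathfrak b(q,\phi).
\]
Accordingly, $U_{\neq}=S(t)U_{\neq}(0)+U^{(1)}+U^{(2)}$, where $U^{(1)}$ and $U^{(2)}$ have zero initial data and correspond to the two source terms. By Lemma \ref{lem-S}, the first part contributes $\lesssim\|U_0\|$ to $Y(T)$.

By Duhamel's formula, Lemma \ref{lem-S} and \eqref{prod},
\[
t^{-1/4}\|U^{(1)}(t)\|_4\lesssim\int_0^tt^{-1/4}(t-s)^{-1/2}s^{-1/4}\rho(s)g(s/2)\,ds .
\]
Substitute $s=ty$ and apply Minkowski's inequality in $L^2(0,T)$. Since $\int_0^1(1-y)^{-1/2}y^{-3/4}dy<\infty$, this part contributes $\lesssim\|\rho\,g(\cdot/2)\|_{L^2(0,T)}$.

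The last part is absent for the disk. The Laplace transform in time of $\curl U^{(2)}$ is $\cT(\lambda+\cT)^{-1}\hat q(\lambda)$. For $\Re\lambda>0$ this multiplier is uniformly bounded on $L^2_{\neq}$, by sectoriality. It is also uniformly bounded for the norm $\|\cdot\|_{-1}$. Indeed, $\varphi=(\lambda+\cT)^{-1}\hat q$ satisfies $\|\nabla\varphi\|^2\le\Re(\hat q,\varphi)$ and $\|\cT\varphi\|_{-1}\lesssim\|\nabla\varphi\|$. By \eqref{J}, $\|q\|+\|q\|_{-1}\lesssim\|rq\|\lesssim\|W/r\|$. Lemma \ref{lem-circle} and Plancherel's theorem now give
\[
\int_1^Tt^{-1/2}\|U^{(2)}\|_4^2\,dt\lesssim\int_0^T\|U^{(2)}\|\,\|\curl U^{(2)}\|\,dt\lesssim\|W/r\|^2_{L^2(0,T;L^2)} .\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{S6}

Both theorems are statements about solutions of \eqref{weak}, so we prove them together.

\begin{lemma}\label{lem-close}
For $T\ge1$,
\begin{equation}\label{close}
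\int_0^T\cP\lesssim\|U_0\|^2+Y(T)\cE(T),\qquad \cE(T)+Y(T)\lesssim\|U_0\|+\|\rho\,g(\cdot/2)\|_{L^2(0,T)} .
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{crude} and \eqref{prod}. By \eqref{rel} with $k=0$, we have $\cE(T)^2\lesssim\|U_0\|^2+\int_0^T\cP$. Hence $\cE(T)\lesssim\|U_0\|+Y(T)$. By \eqref{vort} and \eqref{crude}, for any $T_1\ge1$,
\[
\|W/r\|_{L^2(0,T;L^2)}\lesssim e^{CT_1}\|U_0\|+T_1^{-1/4}\cE(T).
\]
Insert this into \eqref{Y}. For $T_1$ large in terms of $B$ and $J$, the last term is absorbed.
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{thm1} and \ref{thm2}}]
\no{\bf Step 1.} The bound \eqref{main1}.

By \eqref{crude} and \eqref{close}, $\cE(T)\lesssim\|U_0\|+\cE(T)^2$ and $\cE(1)\lesssim\|U_0\|$. Since $\cE$ is continuous, there is $R_0=R_0(B,J)>0$ such that $\cE(\infty)\lesssim\|U_0\|$ whenever $\|U_0\|\le R_0$.

For general data, split $(0,T)$ into $(0,1)$, the set in \eqref{bad}, and the rest. On the first part use \eqref{crude}. On the second use $\rho(t)^2g(t/2)^2\lsR1/t$. This gives
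\[
\|\rho\,g(\cdot/2)\|_{L^2(0,T)}\le C(\eps,B,J,R)+\sqrt2\,\eps\,\cE(T).
\]
Choose $\eps$ small in terms of $B$ and $J$. Then \eqref{close} gives $\cE(\infty)\lsR1$, which is $\lsR\|U_0\|$ if $\|U_0\|\ge R_0$. This proves \eqref{main1}. Since $\rho\lsR1$, \eqref{close} also gives
\begin{equation}\label{Pint}
\int_0^\infty\cP\,dt\lsR\|U_0\|^2 .
\end{equation}

\no{\bf Step 2.} The convergence \eqref{main2}.

First, $tg(t)^2\le2\int_{t/2}^tg^2\to0$. Next, $h_t/\|h_t\|\rightharpoonup0$ in $L^2$, because $|h_t|\le1$ and $\|h_t\|\to\infty$. So \eqref{a-est} and \eqref{Pint} give $\|a(t)h_t\|\to0$.

By \eqref{avE} and Proposition \ref{prop-small}, $\sqrt t\,\|\curl v(t)\|+t^{1/4}\|v(t)\|_4\to0$. In particular the bounded family $v(t)$ tends to zero weakly in $L^2$. By \eqref{self} and \eqref{unif},
\[
\|v(t)\|^2\lsR|(U_0,v(t))|+\sqrt t\,\|\curl v(t)\|+t^{1/4}\|v(t)\|_4\longrightarrow0 .
\]
Hence $\|U(t)\|\le\|a(t)h_t\|+\|v(t)\|\to0$.
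\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{S7}

In this section $J=1$. We use self-similar variables, as in \cite{GW,AHL1}. Fix $t_0\ge\max(2,1/(8c))$ and put
\[
\tau=\log(t+t_0),\qquad \xi=e^{-\tau/2}x,\qquad w(\tau,\xi)=e^\tau W(t,x),\qquad \mathsf u(\tau,\xi)=e^{\tau/2}U(t,x).
\]
Let $X=L^2(\R^2;e^{|\xi|^2/4}d\xi)$ and $X^1=\{f\in X:\nabla f\in X\}$. Then $w(\tau_0)\in X$, where $\tau_0=\log t_0$. Integrating $f^2\dive(\xi e^{|\xi|^2/4})$ by parts gives
\begin{equation}\label{X}
\|f\|_X\le\|\nabla f\|_X,\qquad \||\xi|f\|_X\le4\|\nabla f\|_X .
\end{equation}
In particular $X^1\subset X$ is compact. In $\{|\xi|>e^{-\tau/2}\}$, with zero boundary values,
\begin{equation}\label{ss}
\pa_\tau w=\cL w-\mathsf u\cdot\nabla w,\qquad \cL=\Delta+\tfrac12\xi\cdot\nabla+1-B|\xi|^{-2}\pa_\theta .
\end{equation}

\subsection{The limiting operator}
We define $\cL$ on the whole plane through its form on $X^1$. The last term of $\cL$ is skew-symmetric. Its form is bounded on $X^1$, because $\|f_{\neq}/|\xi|\|_X\le\|\nabla f_{\neq}\|_X$. Moreover, $-\Re\langle\cL f,f\rangle_X=\|\nabla f\|_X^2-\|f\|_X^2$. So $e^{\tau\cL}$ is a compact analytic semigroup, and its growth on each spectral subspace is determined by the eigenvalues.

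\begin{lemma}\label{lem-spec}
On the angular mode $k$, the eigenvalues of $\cL$ are $-\frac12\mu_k-n$, where $n=0,1,\dots$ and $\mu_k=\sqrt{k^2+ikB}$. Consequently, as $L\to\infty$, the operator $e^{L\cL}$ converges in norm to $f\mapsto(\int f)G_1$. On $X_{\neq}$ its norm is $O(e^{-\kappa L})$ for every $\kappa<\kappa_\star$.
\end{lemma}
\begin{proof}
Put $y=|\xi|^2/4$ and $f=|\xi|^{\mu_k}e^{-y}p(y)e^{ik\theta}$. Then $\cL f=\lambda f$ becomes Kummer's equation
\[
yp''+(\mu_k+1-y)p'-(\lambda+\tfrac12\mu_k)p=0 .
\]
The condition $f\in X^1$ selects the solution that is regular at $0$. This solution grows like $e^y$ times a power of $y$, so that $f\notin X$, unless $\lambda+\mu_k/2=-n$. In that case it is a polynomial.

The eigenvalue $0$ occurs only for $k=0$, where $\cL$ is self-adjoint, and its eigenfunction is $G_1$. Finally, $\Re\mu_k$ increases with $|k|$, and $\Re\mu_{\pm1}=2\kappa_\star$.
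\end{proof}

\subsection{Comparison with the limiting semigroup}

\begin{lemma}\label{lem-X}
There is an absolute constant $\delta_0>0$ such that, for every $\Lambda>0$, the inequality
\begin{equation}\label{Ehrling}
\frac d{d\tau}\|f\|_X^2+\Lambda\|f\|_X^2\le C_\Lambda\|f\|_1^2
\end{equation}
holds for $f=w$ and for $f=w_{\neq}$ whenever $\|w\|_X\le\delta_0$. For $f=w$ it also holds whenever $\|\mathsf u^r\|_4\le\delta_0$.
\end{lemma}
\begin{proof}
Put $\bar{\mathsf u}=\mathsf u-\mathsf u_{\neq}$. Since $\mathsf u\in L^2$, we have $\bar{\mathsf u}=-K(\xi)\int_{|\xi'|>|\xi|}w\,d\xi'$. Hence $|\bar{\mathsf u}|\le C\|w\|_X/|\xi|$. By Lemma \ref{lem-circle} and scaling,
\[
\|\mathsf u_{\neq}\|_\infty\le2\|K*w_{\neq}\|_\infty\le C(\|w_{\neq}\|_1+\|w_{\neq}\|_4)\le C\|\nabla w_{\neq}\|_X .
\]
Also $\mathsf u\cdot\nabla w=\dive(\bar{\mathsf u}\,w_{\neq}+\mathsf u_{\neq}w)$. Thus both $f=w$ and $f=w_{\neq}$ satisfy, outside the obstacle, an equation
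\begin{equation}\label{fF}
\pa_\tau f=\cL f+\dive F,\qquad \|F\|_X\le C\|w\|_X\|\nabla f\|_X .
\end{equation}
By \eqref{X}, $|\langle\dive F,f\rangle_X|\le3\|F\|_X\|\nabla f\|_X$. For $f=w$ we also have
\[
|\langle\mathsf u\cdot\nabla w,w\rangle_X|=\tfrac14|\langle|\xi|\mathsf u^rw,w\rangle_X|\le C\|\mathsf u^r\|_4\|\nabla w\|_X^2 .
\]
So under either hypothesis,
\begin{equation}\label{Xenergy}
\frac d{d\tau}\|f\|_X^2+\|\nabla f\|_X^2\le2\|f\|_X^2 .
\end{equation}
The compactness of $X^1\subset X$ gives $(\Lambda+2)\|f\|_X^2\le\|\nabla f\|_X^2+C_\Lambda\|f\|_1^2$, and \eqref{Ehrling} follows.
\end{proof}

\begin{lemma}\label{lem-comp}
For all $L,\eta>0$ there is $\delta=\delta(L,\eta,B)\in(0,\delta_0)$ with the following property. If $e^{-\tau}\le\delta$ and $\|w\|_X\le\delta$ on $[\tau,\tau+L]$, then $f=w$ and $f=w_{\neq}$ satisfy
\begin{equation}\label{comp}
\|f(\tau+L)-e^{L\cL}f(\tau)\|_X\le\eta\|f(\tau)\|_X .
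\end{equation}
\end{lemma}
\begin{proof}
Suppose not. After translating time and normalizing, we obtain functions $f_n$ on $[0,L]$ that violate \eqref{comp} and have $\|f_n(0)\|_X=1$. They solve \eqref{fF} outside disks whose radii tend to zero, and $\|F_n\|_X=o(1)\|\nabla f_n\|_X$.

By \eqref{Xenergy}, $f_n$ is bounded in $L^\infty(0,L;X)\cap L^2(0,L;X^1)$. For $\varphi\in C_c^\infty(\R^2\setminus\{0\})$, the functions $\langle f_n,\varphi\rangle_X$ are equicontinuous. Such $\varphi$ are dense in $X^1$ by Lemma \ref{lem-dense}. Along a subsequence, therefore, $f_n(\tau)\rightharpoonup f(\tau)$ in $X$ for each $\tau$, and $f(\tau)=e^{\tau\cL}f(0)$.

Since $X^1\subset X$ is compact, $f_n\to f$ in $L^2(0,L;X)$. We may assume that $f_n(\tau)\to f(\tau)$ in $X$ for almost every $\tau$. For such $\tau$, \eqref{Xenergy} gives $\limsup\|f_n(L)\|_X\le e^{L-\tau}\|f(\tau)\|_X$. Letting $\tau\to L$, we see that $f_n(L)\to f(L)$ in $X$. Also $e^{L\cL}f_n(0)\to f(L)$, because $e^{L\cL}$ is compact. This is a contradiction.
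\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
\no{\bf Step 1.} The bound $\|w(\tau)\|_X=O(1/\tau)$.

The function $\log r$ is harmonic and vanishes on $\pa\Omega$. The vorticity equation and Kato's inequality give
\[
\frac d{dt}\int W\log r\,dx=\int\frac{WU^r}r\,dx,\qquad \frac d{dt}\int|W|\log r\,dx\le\cP .
\]
By \eqref{Pint}, the limit $I_\infty$ exists and $\int|W|\log r\,dx$ is bounded. Splitting at $r=t^{1/4}$ and using \eqref{unif}, we get
\[
\|w\|_1=\|W(t)\|_1\le\pi\sqrt t\,\|W(t)\|_\infty+\frac4{\log t}\int|W|\log r\,dx=O(1/\tau).
\]
By Proposition \ref{prop-small}, $\|\mathsf u^r\|_4\to0$. So \eqref{Ehrling} gives $\|w(\tau)\|_X=O(1/\tau)$. In particular, for any $L$ and $\eta$, inequality \eqref{comp} holds for all large $\tau$.

\no{\bf Step 2.} Proof of (i).

Apply \eqref{comp} to $f=w$, with $L$ large and $\eta$ small. By Lemma \ref{lem-spec}, the distance in $X$ from the bounded family $\tau w(\tau)$ to the line $\R G_1$ tends to zero. Moreover,
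\[
\int W\log r\,dx=\frac\tau2\int w\,d\xi+O(\|w\|_X),
\]
so $\tau\int w\to2I_\infty$. Hence $\tau w(\tau)\to2I_\infty G_1$ in $X$. This gives the first limit in \eqref{main3}, since $8(t+t_0)\le10t$ for large $t$.

We have $a(t)=-\frac1{2\pi}\int W\,dx$, so $a(t)\log t\to-I_\infty/\pi$. The function $\curl v=W-a\curl h_t$ has zero integral. In the variable $\xi$, its norm in $X$ is $O(1/\tau)$. For $\zeta\in X$ with zero integral, Plancherel's theorem gives $\|K*\zeta\|\le C\|\zeta\|_X$. Hence $\|v(t)\|=O(1/\log t)$ by Lemma \ref{lem-circle}. The second limit follows from $\|h_t\|^2=\pi\log t+O(1)$.

\no{\bf Step 3.} Proof of (ii).

Let $\kappa<\kappa_\star$. Choose $L$ so that $\|e^{L\cL}\|\le\frac12e^{-\kappa L}$ on $X_{\neq}$, and take $\eta=\frac12e^{-\kappa L}$. By \eqref{comp}, $\|w_{\neq}(\tau+L)\|_X\le e^{-\kappa L}\|w_{\neq}(\tau)\|_X$ for all large $\tau$. Iterating gives $\|w_{\neq}(\tau)\|_X=O(e^{-\kappa\tau})$.

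\no{\bf Step 4.} Proof of (iii).

We use an invariant cone. Let $\Pi$ be the spectral projection in $X_{\neq}$ for the eigenvalues $-\mu_{\pm1}/2$. It has finite rank and preserves real functions. The rest of the spectrum lies in $\{\Re\lambda\le-\kappa_\star-2\eps_0\}$ for some $\eps_0>0$. Put
\[
\mathcal C=\{f\in X_{\neq}:\ \|(1-\Pi)f\|_X\le\|\Pi f\|_X\}.
\]
Let $0<\eps\le\eps_0$ and $\beta=e^{-(\kappa_\star+\eps)L}$. For all large $L$,
\[
\|e^{L\cL}\Pi f\|_X\ge2\beta\|\Pi f\|_X,\qquad \|e^{L\cL}(1-\Pi)f\|_X\le\tfrac12\beta\|(1-\Pi)f\|_X .
\]
On $\mathcal C$ we have $\|f\|_X\le2\|\Pi f\|_X$. So if \eqref{comp} holds with $\eta$ small in terms of $\beta$ and $\Pi$, then
\begin{equation}\label{cone}
w_{\neq}(\tau)\in\mathcal C\quad\Longrightarrow\quad w_{\neq}(\tau+L)\in\mathcal C\ \text{ and }\ \|\Pi w_{\neq}(\tau+L)\|_X\ge\beta\|\Pi w_{\neq}(\tau)\|_X .
\end{equation}

Fix such a pair $(L_0,\eta_0)$ for $\eps=\eps_0$, and let $\delta$ be given by Lemma \ref{lem-comp}. By density, $\mathcal C$ contains a real nonzero $f_0\in C_c^\infty(\R^2\setminus\{0\})$. Choose $t_0=e^{\tau_0}\ge\max(2,1/\delta)$ so large that $f_0$ is supported in $\{|\xi|>t_0^{-1/2}\}$. Take the data for which $w(\tau_0)$ is a small nonzero multiple of $f_0$. Then $W_0\in C_c^\infty(\Omega)$ and $U_0\in\cV$.

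The norm $\|w\|_1$ is nonincreasing. So \eqref{Ehrling} and a continuity argument give $\|w(\tau)\|_X\le C\|w(\tau_0)\|_X\le\delta$ for all $\tau\ge\tau_0$. By \eqref{cone}, $w_{\neq}(\tau_0+nL_0)\in\mathcal C\setminus\{0\}$ for all $n$.

Now let $\kappa>\kappa_\star$. Take $\eps<\min(\eps_0,\kappa-\kappa_\star)$, and let $L$ be a large multiple of $L_0$. By Step 1, \eqref{cone} holds with these values for all large $\tau$. Hence $e^{\kappa\tau}\|w_{\neq}(\tau)\|_X$ is unbounded. By \eqref{Ehrling} with $\Lambda>2\kappa$, so is $e^{\kappa\tau}\|w_{\neq}(\tau)\|_1$.
\end{proof}

\appendix

\section{Well-posedness of the perturbation equation}\label{AppA}

For $\phi\in\cV$, integration by parts gives $\|\nabla\phi\|^2=\|\curl\phi\|^2+\|\phi\|^2_{L^2(\pa\Omega)}$. The trace inequality and Ladyzhenskaya's inequality then give
\begin{equation}\label{H1}
\|\phi\|_{H^1}\le C(\|\phi\|+\|\curl\phi\|),\qquad \|\phi\|_4^2\le C\|\phi\|\|\phi\|_{H^1}.
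\end{equation}
Since $H$ is bounded and $(WU^\perp,U)=0$, the classical Galerkin construction for the free boundary condition \cite[Chapter 1]{Li} applies to \eqref{weak}. It gives a global solution in the class stated in the introduction. If $U_1$ and $U_2$ are two solutions, the transport terms in the energy identity for $U_1-U_2$ are at most $\|W_1-W_2\|\,\|u_1\|_4\|U_1-U_2\|_4$. Uniqueness follows, since $u_1\in L^4(0,T;L^4)$.

By standard parabolic regularity, the solution is smooth for $t>0$, with $W(t)\in H^2\cap H^1_0$ and $J\pa_tW+u\cdot\nabla W=\Delta W$. Under the hypotheses of Theorem \ref{thm3}, $U\in L^2(0,T;L^\infty)$. The energy estimate with truncated Gaussian weights then gives $w\in C([\tau_0,\infty);X)\cap L^2_{\rm loc}([\tau_0,\infty);X^1)$. This justifies the computations of Section \ref{S7}.

\section{Basic calculus}\label{AppB}

\begin{lemma}\label{lem-h}
The norm $\|h_t\|$ increases with $t$, and $\|h_t\|^2=\pi\log t+O(1)$ for $t\ge1$. For all $s,t>0$,
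\begin{gather*}
\|h_t-h_s\|^2\le\pi|\log(t/s)|,\qquad \|h_t\|_{4/3}\le Ct^{1/4},\qquad \|H-h_t\|_\infty\le t^{-1/2},\\
\|\curl h_t\|_1=2\pi,\qquad \|\curl h_t\|^2=\pi/(2t).
\end{gather*}
\end{lemma}
\begin{proof}
Put $y=r^2-1$. Then $dx=\pi\,dy$ on radial functions, $|h_t|=e^{-y/4t}(1+y)^{-1/2}$ and $\curl h_t=-e^{-y/4t}/(2t)$. For the difference, use $\int_0^\infty|e^{-y/4t}-e^{-y/4s}|\,dy/y=|\log(t/s)|$. Also $|H-h_t|\le\min(1/r,\,r/(4t))$. The other statements follow by direct integration.
\end{proof}

\begin{lemma}\label{lem-circ}
For $\phi\in\cV$, put $a[\phi]=\frac1{2\pi}\int_0^{2\pi}\phi^\theta(1,\theta)\,d\theta$. Then
\[
|a[\phi]|\,\|h_t\|^2\le|(\phi,h_t)|+\sqrt{2\pi t}\,\|\curl\phi\| .
\]
In particular, $\|a[\phi]h_t\|\le\|\phi\|+C\sqrt t\,\|\curl\phi\|$ for $t\ge1$.
\end{lemma}
\begin{proof}
Write $h_t=\nabla^\perp\Psi$, with $\Psi$ radial and $\Psi(\infty)=0$. Hardy's inequality gives $\|\Psi\|\le\|r\Psi'\|=\sqrt{2\pi t}$. By Stokes' formula,
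\[
(\curl\phi,\Psi)+(\phi,h_t)=-2\pi\Psi(1)\,a[\phi]=a[\phi]\,(H,h_t).
\]
It remains to note that $(H,h_t)\ge\|h_t\|^2$.
\end{proof}

The homogeneous Ladyzhenskaya inequality with $\curl\phi$ in place of $\nabla\phi$ fails on $\cV$, as the fields $h_t$ show. It holds when the circulation vanishes. The proof uses the classical circle theorem.

\begin{lemma}\label{lem-circle}
Let $v\in\cV$ with $a[v]=0$. There is $\tilde v\in H^1_\sigma(\R^2)$ with $\curl\tilde v=\mathbf 1_\Omega\curl v$ and
\[
\|\tilde v\|\le C(\|v\|+\|\curl v\|),\qquad \|v-\tilde v\|_{L^p(\Omega)}\le\|\tilde v\|_{L^p(r<1)}\quad(2\le p\le\infty).
\]
Moreover, $\|v\|_4^2\le C\|v\|\|\curl v\|$.
\end{lemma}
\begin{proof}
For $\varphi\in C_c^\infty(\R^2)$,
\[
\int_\Omega\varphi\curl v=-\int_\Omega v\cdot\nabla^\perp\varphi-\int_{\pa\Omega}v^\theta\varphi .
\]
Since $a[v]=0$, we may subtract from $\varphi$ its mean over the circle in the last integral. So the right side is at most $C\|v\|_{H^1}\|\nabla\varphi\|$ in absolute value. Hence there is $\psi$ with $\Delta\psi=\mathbf 1_\Omega\curl v$ and $\|\nabla\psi\|\le C\|v\|_{H^1}$. Put $\tilde v=\nabla^\perp\psi$. Then $\|\nabla\tilde v\|=\|\curl v\|$.

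Let $x^*=x/|x|^2$. The field $\nabla^\perp(\psi(x)-\psi(x^*))$ belongs to $\cH$ and has the same curl as $v$. An expansion in $\theta$ shows that $\cH$ contains no nonzero curl-free field, so this field equals $v$. Thus $|v-\tilde v|(x)=r^{-2}|\tilde v(x^*)|$, and a change of variables gives the $L^p$ bound.

If $\|\curl v\|\ge\|v\|$, the last claim follows from \eqref{H1}. Otherwise $\|\tilde v\|\le C\|v\|$, and $\|v\|_4^2\le4\|\tilde v\|_4^2\le C\|v\|\|\curl v\|$.
\end{proof}

\begin{lemma}\label{lem-dense}
$C^\infty_{c,\sigma}(\R^2\setminus\{0\})$ is dense in $H^1_\sigma(\R^2)$, and $C^\infty_c(\R^2\setminus\{0\})$ is dense in $X^1$.
\end{lemma}
\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. Put $\chi_\eps=\chi(\log r/\log\eps)$. Then $|\nabla^j\chi_\eps|\le Cr^{-j}|\log\eps|^{-1}\mathbf 1_{\eps\le r\le\sqrt\eps}$ for $j=1,2$. For $\psi\in C_c^\infty(\R^2)$, it follows that $\chi_\eps\psi\to0$ in $X^1$ and $\chi_\eps(\psi-\psi(0))\to0$ in $H^2$. So $\psi$ is approximated by $(1-\chi_\eps)\psi$, and $\nabla^\perp\psi$ by $\nabla^\perp\big(\psi-\chi_\eps(\psi-\psi(0))\big)$. Both vanish near the origin.
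\end{proof}

\begin{thebibliography}{99}

\bibitem{AHL1} X. An, T. He and T. Li, Enhanced dissipation and nonlinear asymptotic stability of the Taylor--Couette flow for the 2D Navier--Stokes equations, arXiv:2112.15357.

\bibitem{AHL2} X. An, T. He and T. Li, Nonlinear asymptotic stability and transition threshold for 2D Taylor--Couette flows in Sobolev spaces, {\it Comm. Math. Phys.} {\bf 405} (2024).

\bibitem{CL} E. A. Carlen and M. Loss, Optimal smoothing and decay estimates for viscously damped conservation laws, with applications to the 2-D Navier--Stokes equation, {\it Duke Math. J.} {\bf 81} (1995), 135--157.

\bibitem{Ca} A. Carpio, Asymptotic behavior for the vorticity equations in dimensions two and three, {\it Comm. Partial Differential Equations} {\bf 19} (1994), 827--872.

\bibitem{GGL} I. Gallagher, Th. Gallay and P.-L. Lions, On the uniqueness of the solution of the two-dimensional Navier--Stokes equation with a Dirac mass as initial vorticity, {\it Math. Nachr.} {\bf 278} (2005), 1665--1672.

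\bibitem{GM} Th. Gallay and Y. Maekawa, Long-time asymptotics for two-dimensional exterior flows with small circulation at infinity, {\it Anal. PDE} {\bf 6} (2013), 973--991.

\bibitem{GW} Th. Gallay and C. E. Wayne, Global stability of vortex solutions of the two-dimensional Navier--Stokes equation, {\it Comm. Math. Phys.} {\bf 255} (2005), 97--129.

\bibitem{GMO} Y. Giga, T. Miyakawa and H. Osada, Two-dimensional Navier--Stokes flow with measures as initial vorticity, {\it Arch. Rational Mech. Anal.} {\bf 104} (1988), 223--250.

\bibitem{GS} A. Grigor'yan and L. Saloff-Coste, Dirichlet heat kernel in the exterior of a compact set, {\it Comm. Pure Appl. Math.} {\bf 55} (2002), 93--133.

\bibitem{Gu} J. Guillod, On the asymptotic stability of steady flows with nonzero flux in two-dimensional exterior domains, {\it Comm. Math. Phys.} {\bf 352} (2017), 201--214.

\bibitem{IKL} D. Iftimie, G. Karch and C. Lacave, Self-similar asymptotics of solutions to the Navier--Stokes system in two dimensional exterior domain, arXiv:1107.2054.

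\bibitem{ILN} D. Iftimie, M. C. Lopes Filho and H. J. Nussenzveig Lopes, Two-dimensional incompressible viscous flow around a small obstacle, {\it Math. Ann.} {\bf 336} (2006), 449--489.

\bibitem{Ka} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{LZZ} T. Li, P. Zhang and Y. Zhang, Nonlinear asymptotic stability of 2D Taylor--Couette flow in the exterior disk, arXiv:2503.20253.

\bibitem{Li} J.-L. Lions, {\it Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.

\bibitem{LMZ} N. Liu, N. Masmoudi and W. Zhao, Long-time behaviour of two-dimensional Navier--Stokes equations in the presence of Couette flow on the half plane, arXiv:2605.21663.

\bibitem{Ma} Y. Maekawa, On stability of steady circular flows in a two-dimensional exterior disk, {\it Arch. Ration. Mech. Anal.} {\bf 225} (2017), 287--374.

\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, {\it Amer. J. Math.} {\bf 80} (1958), 931--954.

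\bibitem{Os} H. Osada, Diffusion processes with generators of generalized divergence form, {\it J. Math. Kyoto Univ.} {\bf 27} (1987), 597--619.

\bibitem{Sc} M. E. Schonbek, $L^2$ decay for weak solutions of the Navier--Stokes equations, {\it Arch. Rational Mech. Anal.} {\bf 88} (1985), 209--222.

\end{thebibliography}

\end{document}
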